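\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lev}{Lev}
\newcommand{\F}{\mathbb F}
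\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bW}{\mathbf W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title[Steinberg homology and local systems]{Steinberg homology and the number\\ of local systems on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne conjectured that the number of Frobenius-fixed irreducible $\ell$-adic local systems with prescribed local monodromy on a curve over a finite field obeys a Lefschetz fixed point formula. We prove this in every rank when the monodromy is tame and is indecomposable at some point. This includes principal unipotent monodromy at a single point, the case left open by Deligne--Flicker. We extract the count from the homology of general linear groups with Steinberg module coefficients.
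\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper applies the algebraic structure of Steinberg modules to a problem of Deligne on counting local systems. We obtain a closed formula for the count and deduce new cases of Deligne's conjecture. We start by recalling the problem.

\subsection{Deligne's conjecture}
Let $X$ be a smooth projective geometrically connected curve over a finite field $\F_q$ of characteristic $p$, and let $\ell\neq p$ be a prime. Let $S$ be a finite set of closed points of $X$. A bar denotes base change to $\overline\F_q$. A \emph{datum} $R$ of rank $n$ assigns to each $s\in\overline S$ an isomorphism class of $n$-dimensional $\overline\Q_\ell$-representations of the inertia group at $s$. We always assume that $R$ is invariant under Frobenius.

Frobenius permutes the isomorphism classes of irreducible $\overline\Q_\ell$-local systems on $\overline X-\overline S$ with local monodromy $R$. Let $N_m(R)$ be the number of fixed points of the $m$th power of this permutation. A \emph{Lefschetz function} is a function
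$$m\longmapsto a_1\lambda_1^m+\dots+a_r\lambda_r^m$$
with $a_i\in\Z$ and $\lambda_i\in\C^\times$. The following is the first part of \cite[Conjecture 2.15]{De}.

\begin{conjecture}[Deligne]\label{conj}
The function $m\mapsto N_m(R)$ is a Lefschetz function.
\end{conjecture}

\subsection{Indecomposable local monodromy}
A tame representation of inertia is indecomposable exactly when it consists of one Jordan block. It is \emph{principal unipotent} if, in addition, the eigenvalue is $1$. Let $\Lambda\subset\C^\times$ be the group generated by the roots of unity, $q$, and the eigenvalues of Frobenius on $H^1(\overline X)$. Our main result is the following.

\begin{theorem}\label{main}
Let $R$ be a tame datum of any rank which is indecomposable at some point of $\overline S$. Then $m\mapsto N_m(R)$ is a Lefschetz function with all $\lambda_i\in\Lambda$.
\end{theorem}

There is no condition on the eigenvalues or the Jordan types at the other points. Theorem \ref{formula} gives a formula for $N_m(R)$.

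\begin{corollary}\label{corDF}
Conjecture \ref{conj} holds if $S$ is nonempty and $R$ is principal unipotent at every point.
\end{corollary}

Deligne--Flicker \cite{DF} proved Corollary \ref{corDF} when $S$ has at least two closed points. They use this hypothesis to move the count to a division algebra. Flicker \cite{Fl} treated one point in rank two. As far as we know, the case of one point was open in every rank $n\geq3$.

\begin{remark}
Conjecture \ref{conj} is also known for $S=\varnothing$, by Drinfeld \cite{Dr} in rank two and by Yu \cite{Yu1} in general. Yu proved it for tame data of rank two \cite{Yu2}. Tame data with eigenvalues in general position were studied by Arinkin (see \cite{De}) and Yu \cite{Yu3}. We do not prove the full conjecture: our method does not cover wild data, or tame data which are decomposable at every point. We also do not address Deligne's prediction for the value of $\sum a_i$.
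\end{remark}

\subsection{Steinberg homology and the count}
Ash--Miller--Patzt \cite{AMP} and Brown--Chan--Galatius--Payne \cite{BCGP} showed that the Steinberg homology of general linear groups forms a Hopf algebra. Its product comes from direct sums and its coproduct comes from subspaces. Miller--Pal--Patzt \cite{MPP} work with these operations on the Steinberg modules themselves, so that they remain available for congruence subgroups. They obtain lower bounds by playing one operation against the other.

We follow this idea over the ring of functions on an affine curve, where it gives equalities. Consider the generating series of the Euler characteristics of Steinberg homology, over all ranks and with level structure. The coproduct shows that this series is inverse to the corresponding series for untwisted homology, which counts local systems. Direct sum decompositions show that it is an Euler product. In fact, it is the character of a free graded-commutative algebra on virtual generators, and this is why the $a_i$ are integers. We use the multiplicative structure only at the level of Euler characteristics.

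Let $\Pi_j(y)$ be the determinant of $1-y\,\mathrm{Frob}^j$ on $H^1(\overline X)$, and let $c_j=\Pi_j(1)$ be the class number over $\F_{q^j}$. For one rational point, the formula reads as follows.

\begin{corollary}\label{corOne}
Let $S$ consist of one rational point, and let $N(n)$ be $N_1(R)$ for the principal unipotent datum $R$ of rank $n$. Let $I_e$ be the number of closed points of $\mathbb G_m$ of degree $e$. Then
$$1+c_1t+\sum_{n\geq2}\big(c_1+(-1)^{n-1}N(n)\big)t^n=\prod_{e\geq1}\Bigg(\sum_{k\geq0}t^{ek}\prod_{i=0}^{k-1}\frac{\Pi_e(q^{ei})}{1-q^{e(i+1)}}\Bigg)^{-I_e}.$$
\end{corollary}

\begin{example}
If $X$ is an elliptic curve, expanding the product gives $N(2)=0$ and $N(3)=q^3\,|X(\F_q)|$.
\end{example}

\begin{remark}
Several other ideas below are borrowed. The unstable part of the building is due to Quillen \cite{Gra}. Sums over torsion classes of products of zeta values appear in Brown \cite{Br}, Gross \cite{Gro} and \cite{DF}. Automorphic forms with one Steinberg component were studied by Laumon \cite{Lau} and Kondo--Yasuda \cite{KY}. Attaching symmetric functions to punctures follows Hausel--Letellier--Rodriguez-Villegas \cite{HLR}. Our use of Borel's rationality criterion is modeled on Dwork \cite{Dw}.
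\end{remark}

\subsection{Overview}
Section \ref{SecReview} translates the count into a question about group homology. Section \ref{SecSt} computes the Euler characteristic of Steinberg homology and inverts it using the coproduct. Section \ref{SecFrob} realizes the resulting Euler product as a trace of Frobenius. The results stated above are proved in Section \ref{SecCount}.

\section{Review of local systems and automorphic forms}\label{SecReview}

In this section, we collect the results that express $N_1(R)$ in terms of homology.

\begin{convention}
Fix an isomorphism $\overline\Q_\ell\cong\C$. Homology has complex coefficients. Let $F$ be the function field of $X$, let $\kappa_v$ be the residue field at a place $v$, and let $\sigma$ generate $\mathrm{Gal}(\overline\F_q/\F_q)$ as the Frobenius element. Fix a place $\infty$ of degree $d$ and a finite set $T$ of other places. Let $A$ be the ring of functions on $X-\infty$.
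\end{convention}

\subsection{Finite general linear groups}
Let $G_k=\prod_{v\in T}\GL_k(\kappa_v)$. Let $\cR$ be the direct sum over $k\geq 0$ of the spaces of class functions on $G_k$. It is a commutative graded ring under parabolic induction. We identify a representation with its character.

Let $\Xi$ be the colimit of the character groups of the $\F_{q^j}^\times$ along the norm maps. This is the group of finite order characters of tame inertia at any geometric point. Its elements fixed by $\sigma^j$ are the characters of $\F_{q^j}^\times$. The element $\sigma$ acts on $\overline T\times\Xi$ by transport of structure. A tame datum on $T$ is the same as a $\sigma$-invariant family of partitions $\mu(s,\xi)$, which list the sizes of the Jordan blocks at $s$ with eigenvalue $\xi$.

For an orbit $\theta\subset\overline T\times\Xi$ above $v$, let $\deg\theta=|\theta|/\deg v$. Such orbits index the cuspidal representations of the groups $\GL_{\deg\theta}(\kappa_v)$. Let $\St_{\theta,j}$ be the generic constituent of the $j$th power of $\theta$ under parabolic induction. For a character $\xi$ of the multiplicative group of the degree $a$ extension of $\kappa_v$, let $R_a^\xi$ be the Deligne--Lusztig character of $\GL_a(\kappa_v)$. We write $h_j,e_j,p_j$ for the complete, elementary and power sum symmetric functions. See \cite[Chapter IV]{Mac} for the following.

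\begin{theorem}[Green]\label{Green}
The ring of class functions on the groups $\GL_k(\kappa_v)$ is a tensor product of copies of the ring of symmetric functions, one for each orbit $\theta$ above $v$. In the factor indexed by $\theta$:
\begin{enumerate}
\item $h_j$ is $\St_{\theta,j}$,
\item $e_j$ is the character $\theta\circ\det$ of $\GL_j(\kappa_v)$ if $\deg\theta=1$,
\item $p_{a/\deg\theta}$ is $(-1)^{a-1}R_a^\xi$ if $\xi$ belongs to $\theta$.
\end{enumerate}
\end{theorem}

For an element $g$ of a finite group, let $\delta_g$ be the class function whose value is the order of the centralizer on the class of $g$, and zero elsewhere. If two matrices $g,g'$ have coprime characteristic polynomials, then $\delta_{g\oplus g'}=\delta_g\delta_{g'}$ under parabolic induction. The following is \cite[Proposition 7.5]{DL} for general linear groups, with the maximal tori of the centralizer indexed by partitions of $k$.

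\begin{theorem}[Deligne--Lusztig]\label{DLthm}
Let $g\in\GL_{ak}(\kappa_v)$ be semisimple. Suppose its characteristic polynomial is the $k$th power of an irreducible polynomial of degree $a$ with root $z$. Let $Q=|\kappa_v|^a$. Then $\delta_g$ is $\prod_{i=1}^k(Q^i-1)$ times the coefficient of $y^k$ in
$$\exp\Bigg(\sum_{j\geq1}\frac{(-1)^{j-1}y^j}{j(Q^j-1)}\sum_{\xi\colon\F_{Q^j}^\times\to\C^\times}\xi(z)^{-1}R^\xi_{aj}\Bigg).$$
\end{theorem}

\subsection{The Langlands correspondence}
For a tame datum $R$ of rank $k$ on $T$, let
$$[R]=\bigotimes_{v\in T}\ \prod_{\theta\text{ above }v}\ \prod_{j\in\mu(\theta)}\St_{\theta,j}\in\cR.$$
In this section, $N_1(R)$ refers to $R$ extended by principal unipotent monodromy at $\infty$. A \emph{twist} of an automorphic representation is its tensor product with $\lambda^{\deg\det}$ for some $\lambda\in\C^\times$.

By Lafforgue \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{Laf}, cuspidal representations $\pi$ of $\GL_k(\A_F)$ correspond to irreducible Weil sheaves of rank $k$, compatibly with twists and with the local correspondence. The monodromy at $\infty$ is principal unipotent exactly when $\pi_\infty$ is an unramified twist of the Steinberg representation. We then call $\pi$ \emph{special}.

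Let $\A^\infty$ be the ring of adeles away from $\infty$. Let $K_k\subset\GL_k(\A^\infty)$ be the group of invertible integral matrices that are congruent to $1$ at the places of $T$. Each $\pi_v$ is generic, and so is fully induced from essentially square-integrable representations \cite[Theorem 9.7]{Ze}. By the description of the local correspondence in depth zero \cite{SZ,SiZ}, the $G_k$-representation $(\pi^\infty)^{K_k}$ is $[R]$ if the sheaf is unramified outside $T\cup\{\infty\}$ and has tame monodromy $R$ on $T$. It is zero otherwise.

\begin{lemma}\label{special}
No special $\pi$ is fixed by a nontrivial twist. There are $N_1(R)$ twist classes of special $\pi$ with $(\pi^\infty)^{K_k}=[R]$.
\end{lemma}

\begin{proof}
The geometric local system underlying an irreducible Weil sheaf is semisimple. If $\pi$ is special, it is also indecomposable because of the monodromy at $\infty$. It is therefore irreducible, and Schur's lemma rules out self-twists. Conversely, a Frobenius-fixed irreducible local system extends to a Weil sheaf, which is unique up to twist.
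\end{proof}

\subsection{Untwisted homology}
Let $C_k=\C[\GL_k(\A^\infty)/K_k]$, which has commuting actions of $\GL_k(F)$ and $G_k$. Define
$$\bG_{k,i}=H_i(\GL_k(F);C_k).$$
This is a sum of homology groups of congruence subgroups of the groups $\GL(P)$, for $P$ a projective $A$-module of rank $k$. The following is the main theorem of \cite{Ha}; see \cite{KY} for the adelic description of the top degree.

\begin{theorem}[Harder]\label{Harder}
Let $k\geq2$. The groups $\bG_{k,i}$ are finite dimensional and vanish for $i\neq0,k-1$. The group $\bG_{k,k-1}$ is the sum of $(\pi^\infty)^{K_k}$ over the cuspidal $\pi$ for which $\pi_\infty$ is one fixed unramified twist of the Steinberg representation.
\end{theorem}

For a finite dimensional graded representation of $G_k$, we write $\chi$ for its Euler characteristic in $\cR$.

\begin{corollary}\label{spectral}
For $k\geq2$,
$$\chi(\bG_k)=d\,\Big(\sum_\eta\eta\circ\det+(-1)^{k-1}\sum_RN_1(R)\,[R]\Big).$$
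Here $\eta$ runs over the twist classes of idele class characters that are tame on $T$ and unramified elsewhere. For $k=1$, the same holds without the second sum.
\end{corollary}

\begin{proof}
By strong approximation, $\bG_{k,0}$ is the sum of the $\eta\circ\det$ with $\eta_\infty=1$. The groups $\bG_{1,i}$ vanish for $i>0$ because $A^\times$ is finite. Twisting by $\lambda$ changes the component at $\infty$ through $\lambda^d$. So, by Lemma \ref{special}, each twist class has exactly $d$ members with a prescribed component at $\infty$.
\end{proof}

By class field theory, each $\sigma$-invariant family $(\xi_s)_{s\in\overline T}$ with $\prod\xi_s=1$ is the monodromy of exactly $c_1$ of the classes $\eta$, and no other families occur.

\section{Algebraic structure of Steinberg homology}\label{SecSt}

In this section, we compute the series $\sum\chi(\bG_k)t^k$ by first computing its analogue with Steinberg coefficients.

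\subsection{The coproduct}
For an $F$-vector space $V$ of dimension $k\geq1$, let $\St(V)$ be the reduced homology in degree $k-2$ of the poset of proper nonzero subspaces. By the Solomon--Tits theorem, this is the only nonzero reduced homology group. Let $\St(0)=\C$.

\begin{definition}
Let $\bB_{k,i}=H_i(\GL_k(F);\St(F^k)\otimes C_k)$.
\end{definition}

The coproduct has components $\St(W)\to\St(W')\otimes\St(W/W')$, obtained by keeping the flags that pass through $W'$; see \cite[Section 4]{MPP}. For $V\neq0$, the components with $W'$ a hyperplane in $W$ form an exact complex
\begin{equation}\label{koszul}
0\to\St(V)\to\bigoplus_{\dim W=k-1}\St(W)\to\dots\to\bigoplus_{\dim W=1}\St(W)\to\St(0)\to0.
\end{equation}
Indeed, the poset of all nonzero subspaces of $V$ is a cone. Filter its augmented chain complex by the dimension of the largest subspace in a flag. By Solomon--Tits, the first page of the spectral sequence is the single row \eqref{koszul}. This sequence goes back to Lusztig \cite{Lu}.

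\begin{proposition}\label{inverse}
Each $\bB_k$ is finite dimensional, and
$$\Big(\sum_{k\geq0}(-1)^k\chi(\bB_k)t^k\Big)\Big(\sum_{k\geq0}\chi(\bG_k)t^k\Big)=1.$$
\end{proposition}

\begin{proof}
Tensor \eqref{koszul} with $C_k$ and take $\GL_k(F)$-homology. By Shapiro's lemma, the term with $\dim W=j$ contributes $H_*(\mathsf P(F);\St(F^j)\otimes C_k)$. Here $\mathsf P$ is the stabilizer of $F^j$. Let $\mathsf U$ be its unipotent radical.

The group $\mathsf U(F)$ is locally finite, so it has no higher homology with coefficients in a complex vector space. It is dense in $\mathsf U(\A^\infty)$, so the coinvariants of $C_k$ are $\C[\mathsf U(\A^\infty)\backslash\GL_k(\A^\infty)/K_k]$. By the Iwasawa decomposition, this is the parabolic induction of $C_j\otimes C_{k-j}$ from $G_j\times G_{k-j}$ to $G_k$. By the K\"unneth theorem, the contribution is the parabolic induction of $\bB_j\otimes\bG_{k-j}$. Finite dimensionality follows by induction on $k$. Exactness gives $\sum_j(-1)^j\chi(\bB_j)\chi(\bG_{k-j})=0$ for $k\geq1$.
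\end{proof}

\subsection{A finite model}
Let $P$ be a projective $A$-module of rank $k\geq1$, let $V=P\otimes_AF$, and let $\Gamma=\GL(P)$. Let $Y$ be the Bruhat--Tits building whose vertices are the homothety classes of lattices $L\subset V\otimes_F F_\infty$. Let $\varpi$ be a uniformizer at $\infty$.

A lattice $L$ extends $P$ to a vector bundle $E_L$ on $X$. A proper nonzero subspace $W\subset V$ determines a subbundle $E_L\cap W$. Using the smallest and largest Harder--Narasimhan slopes, define
$$\gap_W(L)=\mu_{\min}(E_L\cap W)-\mu_{\max}\big(E_L/(E_L\cap W)\big).$$
This is positive exactly when $W$ is a step of the Harder--Narasimhan filtration of $E_L$. Neither of the two slopes decreases when $L$ is enlarged, and both increase by $d$ when $L$ is replaced by $\varpi^{-1}L$. Thus $\gap_W$ is a function on vertices, and it varies by at most $d$ on a simplex.

\begin{definition}
Let $U_W\subset Y$ be the full subcomplex on the vertices with $\gap_W>0$, and let $Y'=\bigcup_WU_W$. For a flag $\cF$ of proper nonzero subspaces, let $U_\cF=\bigcap_{W\in\cF}U_W$, with $U_\varnothing=Y$.
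\end{definition}

The following is a version with fixed points of an argument of Quillen \cite{Gra}.

\begin{lemma}\label{model}
The stabilizer in $\Gamma$ of a simplex is finite and fixes the simplex pointwise. There are finitely many orbits of simplices outside $Y'$. If $\gamma\in\Gamma$ has finite order and preserves $\cF$, then the fixed set $U_\cF^\gamma$ is contractible.
\end{lemma}

\begin{proof}
Since $\det\Gamma\subset\F_q^\times$, an element that stabilizes a simplex fixes each of its lattices $L$. It therefore lies in the finite group $\mathrm{Aut}(E_L)$. At a vertex of a simplex outside $Y'$, all gaps are at most $d$. Up to twisting by $\mathcal O(\infty)$, there are finitely many such bundles. Since $Y$ is locally finite, the second claim follows.

The set $Y^\gamma$ is nonempty and convex, and so is contractible. A point of $Y$ is an increasing right-continuous family of lattices $(L_s)_{s\in\mathbb R}$ with $L_{s+1}=\varpi^{-1}L_s$, up to translation in $s$. The $L_s$ represent the vertices of the smallest simplex containing the point. For $W\in\cF$ and $\tau\geq0$, send this family to
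$$L'_s=L_s+\big(L_{s+\tau}\cap(W\otimes_FF_\infty)\big).$$
Every simplex lies in an apartment adapted to $W$, and in such an apartment this map is a translation. So we obtain a continuous semiflow on $Y$, which commutes with $\gamma$.

We have $L_s\subset L'_s\subset L_{s+\tau}$. The lattice $L'_s$ agrees with $L_{s+\tau}$ on $W$ and with $L_s$ on $V/W$. It follows that
\begin{align*}
\gap_{W'}(L'_s)&\geq\gap_{W'}(L_{s+\tau})&&\text{for }W'\subset W,\\
\gap_{W'}(L'_s)&\geq\gap_{W'}(L_s)&&\text{for }W'\supset W,\\
\gap_W(L'_s)&\geq\gap_W(L_s)+d\lfloor\tau\rfloor.
\end{align*}
These semiflows therefore preserve $U^\gamma_\cF$. Running them one after another for a long time moves any compact subset of $Y^\gamma$ into $U_\cF^\gamma$. So $U_\cF^\gamma$ is nonempty, and every sphere in it is null-homotopic in it.
\end{proof}

Let $D^\gamma_*$ be the augmented chain complex of the poset of proper nonzero $\gamma$-invariant subspaces, with flags of length $j$ in degree $j$. Let $Z_\gamma$ be the centralizer of $\gamma$ in $\Gamma$.

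\begin{lemma}\label{nerve}
For $\gamma$ of finite order, $C_*(Y^\gamma,Y'^\gamma)$ and $D_*^\gamma$ are quasi-isomorphic complexes of $Z_\gamma$-modules.
\end{lemma}

\begin{proof}
Form the double complex $\bigoplus_\cF C_*(U_\cF^\gamma)$, where $\cF$ runs over the $\gamma$-invariant flags, including the empty one. By Lemma \ref{model}, it is quasi-isomorphic to $D^\gamma_*$. For a simplex of $Y^\gamma$, the subspaces $W$ with $U_W$ containing the simplex are Harder--Narasimhan steps, so they form a $\gamma$-invariant flag. The complex of its subflags is acyclic unless this flag is empty. So the double complex is also quasi-isomorphic to $C_*(Y^\gamma,Y'^\gamma)$.
\end{proof}

\subsection{The product formula}
We use the $L^2$-Euler characteristic $\chi^{(2)}$. For a group $Z$, the $L^2$-Betti numbers of a complex of $\C Z$-modules are the von Neumann dimensions of its derived tensor product with the group von Neumann algebra. We need the following facts \cite[Theorems 6.54, 6.80, 7.2]{Luck}.
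\begin{enumerate}
\item The $L^2$-Betti numbers of $\C[Z/H]$ are those of the group $H$. In particular, $\chi^{(2)}(\C[Z/H])=1/|H|$ for finite $H$.
\item They vanish if $H$ has an infinite amenable normal subgroup.
\item $\chi^{(2)}$ is additive in exact sequences and multiplicative for products of groups, when the total $L^2$-Betti numbers are finite.
\item If $H$ acts on a contractible complex with finite stabilizers and the sum $\sum_c1/|H_c|$ over orbits of cells is finite, then the total $L^2$-Betti number of $H$ is finite and $\chi^{(2)}(H)=\sum_c(-1)^{\dim c}/|H_c|$.
\end{enumerate}

For a nonempty finite set $\Sigma$ of places, let $B_\Sigma$ be the permutation representation $\C^{\overline\Sigma}$ modulo the constants. Define
$$w_k^{(e)}=\prod_{i=0}^{k-1}\frac{\Pi_e(q^{ei})\det(1-q^{ei}\sigma^e\mid B_\infty)}{1-q^{e(i+1)}}.$$
Note that $\det(1-\sigma^e\mid B_\infty)$ is $d$ if $e$ is prime to $d$, and is $0$ otherwise.

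\begin{lemma}\label{mass}
For $k\geq1$, the sum of $\chi^{(2)}(\GL(P))$ over the isomorphism classes of projective $A\otimes\F_{q^e}$-modules $P$ of rank $k$ is $-w^{(e)}_k$.
\end{lemma}

\begin{proof}
If $e$ is not prime to $d$, then $A\otimes\F_{q^e}$ has infinitely many units, and both sides vanish by (2). Otherwise we may extend the constant field and assume $e=1$. We apply (4) to $Y$.

Orbits of vertices, for all $P$ together, correspond to bundles of rank $k$ with degree in $[0,kd)$. By Siegel's formula \cite{HN}, the sum of $1/|\mathrm{Aut}(E)|$ over the bundles of rank $k$ and a given degree is
$$\frac{c_1}{q-1}\prod_{i=1}^{k-1}\frac{\Pi_1(q^i)}{(1-q^i)(1-q^{i+1})}.$$
The simplices with $j$ vertices that contain a given vertex correspond to the filtrations of $\kappa_\infty^k$ with $j$ nonzero quotients. Let $f_j$ be their number, and let $Q=q^d$. Euler's identity
$$\log\sum_{i\geq0}\frac{y^i}{(1-Q)\cdots(1-Q^i)}=\sum_{i\geq1}\frac{y^i}{i(1-Q^i)}$$
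gives $\sum_j(-1)^{j-1}f_j/j=\frac1k\prod_{i=1}^{k-1}(1-Q^i)$. The required sum is the product of this number, Siegel's mass, and $kd$. It equals $-w^{(1)}_k$ because $\det(1-y\sigma\mid B_\infty)=(1-y^d)/(1-y)$.
\end{proof}

Below, $f$ runs over the closed points of $\mathbb G_m$, viewed as monic irreducible polynomials over $\F_q$, and $e=\deg f$. Let $\delta(f^k)\in\cR$ be the function $\delta_g$ for a semisimple $g\in G_{ek}$ with characteristic polynomial $f^k$ at every place of $T$.

\begin{theorem}\label{euler}
We have
$$\sum_{k\geq0}(-1)^k\chi(\bB_k)t^k=\prod_f\Big(\sum_{k\geq0}w_k^{(e)}\delta(f^k)\,t^{ek}\Big).$$
Consequently, $\sum_k\chi(\bG_k)t^k$ is the inverse of this product.
\end{theorem}

\begin{proof}
Let $k\geq1$, and let $\Lev(P)$ be the $G_k$-torsor of trivializations of $P$ at the places of $T$. By Shapiro's lemma,
$$\bB_k=\bigoplus_{[P]}H_*\big(\GL(P);\St(V)\otimes\C[\Lev(P)]\big).$$
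By Lemma \ref{nerve} with $\gamma=1$, the complex $C_*(Y,Y')$ is quasi-isomorphic to $\St(V)$ placed in degree $k-1$. For a finite subgroup $H\subset\Gamma$, the $H$-coinvariants of $\C[\Lev(P)]$ have character $|H|^{-1}\sum_{\gamma\in H}\delta_\gamma$. Summing over the finitely many orbits of simplices $c$ outside $Y'$, we obtain
$$(-1)^{k-1}\chi(\bB_k)=\sum_{[P]}\sum_{[c]}\frac{(-1)^{\dim c}}{|\Gamma_c|}\sum_{\gamma\in\Gamma_c}\delta_\gamma=\sum_{[P]}\sum_{[\gamma]}\rho(P,\gamma)\,\delta_\gamma.$$
In the last sum, $[\gamma]$ runs over the conjugacy classes of elements of finite order in $\Gamma$. The number $\rho(P,\gamma)$ is the sum of $(-1)^{\dim c}/|(Z_\gamma)_c|$ over the $Z_\gamma$-orbits of simplices of $Y^\gamma$ outside $Y'$. By (1) and Lemma \ref{nerve}, it is the $L^2$-Euler characteristic of $D_*^\gamma$ over $Z_\gamma$.

Suppose $p$ divides the order of $\gamma$. Then a power $\gamma_u\neq1$ of $\gamma$ is unipotent. The proper invariant subspace $W_0=\ker(\gamma_u-1)$ meets every nonzero invariant subspace nontrivially. The inclusions $W\supset W\cap W_0\subset W_0$ contract the poset of proper nonzero invariant subspaces. Thus $D^\gamma_*$ is acyclic and $\rho(P,\gamma)=0$.

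Now suppose the order of $\gamma$ is prime to $p$. Its minimal polynomial is then a product of $r$ distinct irreducible polynomials $f$ over $\F_q$. Accordingly $P=\bigoplus P_f$, where $P_f$ is a projective $A\otimes\F_{q^e}$-module of some rank $k_f\geq1$. Isomorphism classes of such pairs $(P,\gamma)$ correspond to families of isomorphism classes $[P_f]$. Moreover,
$$Z_\gamma=\prod_f\GL(P_f)\qquad\text{and}\qquad\delta_\gamma=\prod_f\delta(f^{k_f}).$$
An invariant flag induces a flag in each $P_f\otimes_AF$. If one of the induced flags is nontrivial, the stabilizer in $Z_\gamma$ has an infinite unipotent normal subgroup, and the flag contributes nothing by (2). The remaining flags consist of sums of the spaces $P_f\otimes_AF$ and are fixed by $Z_\gamma$. They are the chains of proper nonempty subsets of an $r$-element set, whose signed count is $(-1)^{r-1}$. Hence
$$\rho(P,\gamma)=(-1)^{r-1}\prod_f\chi^{(2)}(\GL(P_f)).$$
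The product formula now follows from Lemma \ref{mass}. The last statement follows from Proposition \ref{inverse}.
\end{proof}

\section{Freeness and traces of Frobenius}\label{SecFrob}

In this section, we show that Euler products like the one in Theorem \ref{euler} are traces of Frobenius on a symmetric algebra. A single algebra will serve all constant field extensions at once.

\subsection{Frobenius modules}
\begin{convention}
Fix integers $n\geq2$ and $b\geq0$ and a finite $\sigma$-stable set $J\subset\overline T\times\Xi$. We use variables $x_{a,i}$ for $a\in J$ and $1\leq i\leq n$, together with $t,u_1,\dots,u_b$. The element $\sigma$ permutes the $x_{a,i}$ through its action on $J$ and fixes the other variables. The \emph{rank} of a monomial is its exponent of $t$.
\end{convention}

For a monomial $\alpha$, let $\xi_\alpha\in\Xi$ be the product, with multiplicity, of the characters $\xi$ of the variables $x_{(s,\xi),i}$ in $\alpha$. If $\alpha$ is fixed by $\sigma^j$ and $z\in\F_{q^j}^\times$, we regard $\xi_\alpha$ as a character of $\F_{q^j}^\times$ and let $\alpha\langle z\rangle=\xi_\alpha(z)^{-1}\alpha$. There is also a norm from $\sigma^{mj}$-fixed monomials to $\sigma^m$-fixed monomials,
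$$\Nm_j(\alpha)=\alpha\cdot\sigma^m\alpha\cdots\sigma^{m(j-1)}\alpha.$$
Both operations extend to ring homomorphisms. Norms compose, and
\begin{equation}\label{twistnorm}
\Nm_j(\alpha)\langle z\rangle=\Nm_j(\alpha\langle z\rangle)\qquad\text{for }z\in\F_{q^m}^\times.
\end{equation}
Indeed, as a character of $\F_{q^{mj}}^\times$, the product of the conjugates of $\xi_\alpha$ is the composite of $\xi_\alpha$ with the field norm.

\begin{definition}
A \emph{Frobenius module} is a super vector space $\bM=\bigoplus_\alpha\bM_\alpha$, graded by monomials, with an even automorphism $\phi$ such that $\phi\bM_\alpha=\bM_{\sigma\alpha}$. We require the following in each rank. Only finitely many $\bM_\alpha$ are nonzero, their sum is a direct sum of finite dimensional graded $\phi$-stable subspaces, and the eigenvalues $\lambda$ of $\phi$ lie in $\Lambda$ and satisfy $\sum|\lambda|<\infty$. The \emph{traces} of $\bM$ are the series
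$$\bM^{(j)}=\sum_{\sigma^j\alpha=\alpha}\str(\phi^j\mid\bM_\alpha)\,\alpha.$$
Let $\cL$ be the ring of functions $m\mapsto\bM^{(m)}$ for $\bM$ supported on the monomial $1$.
\end{definition}

Direct sums, parity reversal and tensor products give sums, negatives and products of traces. If $\bL$ is supported in positive rank, its free graded-commutative algebra is a Frobenius module, and
\begin{equation}\label{sym}
\Sym(\bL)^{(m)}=\exp\Big(\sum_{j\geq1}\frac1j\Nm_j\big(\bL^{(mj)}\big)\Big).
\end{equation}
We will often use the following standard fact. If an operator permutes $j$ tensor factors cyclically, with Koszul signs, then its supertrace is the supertrace of its $j$th power on one factor.

\begin{lemma}\label{borel}
Let $N_m$ be the number of fixed points of the $m$th power of a permutation. If $m\mapsto N_m$ lies in $\cL$, then it is a Lefschetz function with all $\lambda_i\in\Lambda$.
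\end{lemma}

\begin{proof}
The series $\exp(\sum_mN_my^m/m)$ is the product of $(1-y^{|o|})^{-1}$ over the finite orbits $o$, so it has integer coefficients. It is also a quotient of two products $\prod(1-\lambda y)$ with $\lambda\in\Lambda$ and $\sum|\lambda|<\infty$, so it is meromorphic on $\C$. By a theorem of Borel \cite{Bo}, a power series with integer coefficients that is meromorphic in a disc of radius greater than $1$ is rational. Its zeros and poles lie in $\Lambda$, and the claim follows by taking logarithms.
\end{proof}

\begin{proposition}\label{free}
Let $\bW$ be a Frobenius module whose rank zero part is the unit $\C$. There is a Frobenius module $\bM$ such that, for all $m\geq1$,
$$\bM^{(m)}=\prod_f\Nm_e\big(\bW^{(me)}\langle z_f\rangle\big)^{-1}.$$
Here $f$ runs over the closed points of $\mathbb G_m$ over $\F_{q^m}$, $e$ is the degree of $f$, and $z_f$ is any root of $f$.
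\end{proposition}

\begin{proof}
Each factor is independent of the choice of root because $\bW^{(me)}$ is invariant under $\sigma$. There is a Frobenius module $\bL$ in positive rank such that $\Sym(\bL)$ and $\bW$ have the same traces. To construct it, take its rank $k$ part to be the direct sum of the rank $k$ part of $\bW$ and the parity reversal of the rank $k$ part of $\Sym(\bL_{<k})$.

By \eqref{twistnorm} and \eqref{sym}, the logarithm of the product is
$$-\sum_{e,j\geq1}\frac1{ej}\sum_{\deg z=e}\Nm_{ej}\big(\bL^{(mej)}\langle z\rangle\big)=-\sum_{a\geq1}\frac1a\Nm_a\Big(\sum_{z\in\F_{q^{ma}}^\times}\bL^{(ma)}\langle z\rangle\Big).$$
Let $\bL_\circ$ be the sum of the $\bL_\alpha$ with $\xi_\alpha=1$. By orthogonality of characters, the inner sum is $(q^{ma}-1)\bL_\circ^{(ma)}$. We may therefore take $\bM=\Sym(\bL_\circ\otimes E)$, where $E$ is the sum of an even line with $\phi=1$ and an odd line with $\phi=q$.
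\end{proof}

\subsection{The local factors}
For an orbit $\theta\subset J$, let $y_\theta$ denote the $n$ monomials $y_{\theta,i}=\prod_{a\in\theta}x_{a,i}$. By Theorem \ref{Green}, there is a ring homomorphism $\ch$ on $\cR$ determined place by place by
$$\ch(\St_{\theta,j})=\begin{cases}(-1)^{j\deg\theta}h_j(y_\theta)&\text{if }\theta\subset J,\\0&\text{otherwise.}\end{cases}$$
For $\theta\subset J$ and $\xi$ belonging to $\theta$, it satisfies $\ch(R_a^\xi)=-p_{a/\deg\theta}(y_\theta)$.

For $s\in\overline T$, let $\mathbf X_s$ be the even space with basis the variables $x_{(s,\xi),i}$. Let $\mathbf Q$ be the sum of even lines on which $\phi$ acts by $q^{-1},q^{-2},\dots$, so that $\mathbf Q^{(j)}=1/(q^j-1)$. Let $\bD_k$ be the tensor product of
$$\bigotimes_{s\in\overline T}\Sym^k(\mathbf X_s\otimes\mathbf Q)$$
with a module whose traces are $\prod_{i=1}^k\det(1-q^{ij}\sigma^j\mid\C^{\overline T})$. Such a module exists because $\det(1-\phi^j\mid H)$ is the $j$th trace of the free graded-commutative algebra on an odd copy of $H$.

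\begin{lemma}\label{local}
Let $f$ be a closed point of $\mathbb G_m$ over $\F_q$ of degree $e$, with root $z$. Then $\ch\delta(f^k)=\Nm_e(\bD_k^{(e)}\langle z\rangle)$.
\end{lemma}

\begin{proof}
The irreducible factors of $f$ over $\kappa_v$ correspond to the $\sigma^e$-orbits of points of $\overline T$ above $v$. Both sides are products over these orbits. Fix one of them and a point $s$ in it. Let $\F_{q^c}$ be the field generated by $z$ and the image of $\kappa_v$ under $s$, and let $Q=q^c$.

By Theorem \ref{DLthm}, the corresponding factor of $\ch\delta(f^k)$ is $\prod_{i=1}^k(1-Q^i)$ times the coefficient of $y^k$ in
\begin{equation}\label{localexp}
\exp\Bigg(\sum_{j\geq1}\frac{y^j}{j(Q^j-1)}\sum_\xi\xi(z)^{-1}p_{cj/|\theta|}(y_\theta)\Bigg).
\end{equation}
Here $\xi$ runs over the characters of $\F_{Q^j}^\times$ with $(s,\xi)\in J$, and $\theta$ is the orbit of $(s,\xi)$. The inner sum is $\Nm_{cj}(\mathbf X_s^{(cj)}\langle z\rangle)$. By \eqref{twistnorm} and \eqref{sym}, the coefficient of $y^k$ is therefore $\Nm_c(\Sym^k(\mathbf X_s\otimes\mathbf Q)^{(c)}\langle z\rangle)$. This is the contribution of the orbit to the tensor product over $\overline T$. The contribution of the orbit to the determinants is $\prod_{i=1}^k(1-Q^i)$.
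\end{proof}

\subsection{Extracting coefficients}
Let $R$ be a tame datum of rank $n$ on $T$ whose partitions $\mu(a)$ are empty for $a\notin J$. The products $h_\mu$ and the monomial symmetric functions are both $\Z$-bases of the symmetric functions. So there are integers $c_{\mu\nu}$, indexed by partitions of the same size, such that the coefficient of $h_\mu$ in a symmetric function is $\sum_\nu c_{\mu\nu}$ times the coefficient of $y^\nu$. For sizes at most $n$, this remains valid with $n$ variables.

\begin{definition}
Let $\langle R\mid-\rangle_m$ be the following $\C[u_1,\dots,u_b]$-linear functional on series of $\sigma^m$-fixed monomials. On $t^n\prod_{a\in J}x_a^{\nu(a)}$, with each $\nu(a)$ a partition of $|\mu(a)|$, its value is $\prod_\theta c_{\mu(\theta)\nu(\theta)}$, where $\theta$ runs over the $\sigma^m$-orbits in $J$. It vanishes on all other monomials in $t$ and the $x_{a,i}$.
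\end{definition}

Let $o_m(T)$ be the number of $\sigma^m$-orbits on $\overline T$. For a tame datum $R'$ of rank $n$, the definition gives
\begin{equation}\label{dual}
\big\langle R\mid t^n\ch[R']\big\rangle_1=\begin{cases}(-1)^{n\,o_1(T)}&\text{if }R'=R,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{coeff}
For every Frobenius module $\bM$, the function $m\mapsto\langle R\mid\bM^{(m)}\rangle_m$ lies in $\cL[u_1,\dots,u_b]$. The function $m\mapsto(-1)^{o_m(T)}$ lies in $\cL$.
\end{lemma}

\begin{proof}
Choose finite dimensional super vector spaces $C_{\mu\nu}$ of superdimension $c_{\mu\nu}$. For a monomial $u^\beta$, consider
$$\bigoplus_{(\nu(a))_{a\in J}}\Big(\bigotimes_{a\in J}C_{\mu(a)\nu(a)}\Big)\otimes\bM_{t^nu^\beta x^\nu}.$$
Let $\phi$ act by permuting the tensor factors according to $\sigma$ and by its given action on $\bM$. Only the $\sigma^m$-fixed families $\nu$ contribute to the supertrace of $\phi^m$, which is the coefficient of $u^\beta$ in $\langle R\mid\bM^{(m)}\rangle_m$. For the second claim, take the tensor product of odd lines indexed by $\overline T$.
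\end{proof}

\section{Consequences for local systems}\label{SecCount}

In this section, we derive the formula for $N_m(R)$ and prove Theorem \ref{main}.

\subsection{The counting formula}
Let $S=\Sigma\sqcup T$ with $\Sigma$ nonempty. Let $R$ be a tame datum of rank $n\geq2$ which is principal unipotent on $\Sigma$. Let $J\subset\overline T\times\Xi$ be the set of pairs that occur in $R$. Let $\beta_1,\dots,\beta_b$ be the eigenvalues of $\sigma$ on $B_\Sigma$.

There is a Frobenius module $\bW$ with traces
$$\bW^{(j)}=\sum_{k\geq0}t^k\,\bD_k^{(j)}\prod_{i=0}^{k-1}\frac{\Pi_j(q^{ij})\prod_{l=1}^b(1-q^{ij}u_l)}{1-q^{(i+1)j}}.$$
For the denominators, use $1/(1-q^{aj})=-\sum_{c\geq1}q^{-acj}$. Let $\bM$ be the module associated to $\bW$ by Proposition \ref{free}.

Setting any $u_l$ equal to $1$ turns every $\bW^{(j)}$, and hence every $\bM^{(m)}$, into $1$. By Lemma \ref{coeff}, $\langle R\mid\bM^{(m)}\rangle_m$ is therefore divisible by $\prod_l(1-u_l)$ in $\cL[u_1,\dots,u_b]$. Define
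\begin{align*}
\Phi_m&=\frac{\langle R\mid\bM^{(m)}\rangle_m}{\prod_l(1-u_l)}\Bigg|_{u_l=\beta_l^m},\\
\Theta_m&=(-1)^{n\,o_m(T)}\,c_m\,\Big\langle R\ \Big|\ t^n\sum_{(\xi_s)}\ \prod_{s\in\overline T}\prod_{i=1}^nx_{(s,\xi_s),i}\Big\rangle_m.
\end{align*}
The sum runs over the $\sigma^m$-invariant families with $(s,\xi_s)\in J$ and $\prod\xi_s=1$. By Lemma \ref{coeff}, both $\Phi$ and $\Theta$ lie in $\cL$. By Theorem \ref{Green}(2) and the description of the classes $\eta$ after Corollary \ref{spectral},
\begin{equation}\label{theta}
\Theta_1=\Big\langle R\ \Big|\ t^n\sum_\eta\ch(\eta\circ\det)\Big\rangle_1.
\end{equation}

\begin{theorem}\label{formula}
For all $m\geq1$,
$$N_m(R)=(-1)^{(n-1)o_m(\Sigma)+n\,o_m(T)}\,(\Phi_m-\Theta_m).$$
\end{theorem}

\begin{proof}
Extending the constant field to $\F_{q^m}$ replaces $q$, $\sigma$, $\beta_l$ and $\bW^{(j)}$ by $q^m$, $\sigma^m$, $\beta_l^m$ and $\bW^{(mj)}$. We may therefore assume $m=1$, provided we allow $\Sigma$ to have any number $r\geq1$ of places. Choose $\infty\in\Sigma$, and let $d$ be its degree.

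\emph{The case $r=1$.} The norm $\Nm_e$ sends $t$ to $t^e$ and $u_l$ to $u_l^e$. By Theorem \ref{euler} and Lemma \ref{local}, setting $u_l=\beta_l$ in $\bM^{(1)}$ gives $\sum_k\ch\chi(\bG_k)t^k$. Also $\prod_l(1-\beta_l)=d$. Corollary \ref{spectral}, together with \eqref{dual} and \eqref{theta}, gives
$$d\,\Phi_1=d\,\big(\Theta_1+(-1)^{n-1+n\,o_1(T)}N_1(R)\big),$$
as required.

\emph{The case $r\geq2$.} For $f$ of degree $e$ with $n=ek$, put
$$a_f=\big\langle R\mid t^n\ch\delta(f^k)\big\rangle_1\prod_{i=0}^{k-1}\frac{\Pi_e(q^{ei})}{1-q^{e(i+1)}}.$$
Call $f$ \emph{inert} if $e$ divides $n$ and is prime to the degree of every place of $\Sigma$.

We first compute $\Phi_1$. Every factor $\Nm_e(\bW^{(e)}\langle z_f\rangle)$ is congruent to $1$ modulo $\Delta=\prod_l(1-u_l)$. So $\bM^{(1)}-1$ is congruent modulo $\Delta^2$ to $-\sum_f(\Nm_e(\bW^{(e)}\langle z_f\rangle)-1)$. Exactly $r-1$ of the $\beta_l$ are equal to $1$, so $\Delta$ vanishes at $u_l=\beta_l$ and only this linear term contributes. Division by $\Delta$ turns $\prod_l(1-u_l^e)$ into $\prod_l(1+u_l+\dots+u_l^{e-1})$. At $u_l=\beta_l$, this is $e^{r-1}$ if $e$ is prime to the degree of every place of $\Sigma$, and is zero otherwise. Hence
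\begin{equation}\label{phi}
\Phi_1=-\sum_{f\text{ inert}}e^{r-1}a_f\prod_{i=1}^{k-1}\det(1-q^{ei}\sigma^e\mid B_\Sigma).
\end{equation}

Next, apply the results of Sections \ref{SecReview} and \ref{SecSt} with the larger set $T'=S-\{\infty\}$. Enlarge $J$ by the pairs $(s,1)$ with $s$ above $\Sigma-\{\infty\}$. Let $R'$ be the restriction of $R$ to $T'$, and let
$$\Psi=\big\langle R'\mid t^n\ch\chi(\bG_n)\big\rangle_1.$$
At each of the $r-1$ new places, this functional takes the coefficient of $h_n$. That coefficient is $(-1)^{n-1}$ in $e_n$, it is $n$ in $p_n$, and it is zero in any product of two symmetric functions of positive degree. By Corollary \ref{spectral},
\begin{equation}\label{psi1}
\Psi=d\,\Big((-1)^{r-1}\Theta_1+(-1)^{n-1+n(o_1(T)+r-1)}N_1(R)\Big).
\end{equation}

We now compute $\Psi$ from Theorem \ref{euler}. Since the functional vanishes on products, only the terms $-w_k^{(e)}\delta(f^k)$ with $ek=n$ contribute. Such a term vanishes unless $e$ is prime to $d$. At a new place $v$, the function $\delta(f^k)$ is a nontrivial product unless $e$ is prime to $\deg v$. So we may assume $f$ is inert. In \eqref{localexp} we then have $Q=q^{e\deg v}$, and only the term with $j=k$ and $\xi=1$ contributes. The factor at $v$ is
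$$\prod_{i=1}^k(1-Q^i)\cdot\frac{n}{k(Q^k-1)}=-e\prod_{i=1}^{k-1}\det(1-q^{ei}\sigma^e\mid\C^{\overline v}).$$
We have $\det(1-\sigma^e\mid B_\infty)=d$, and $B_\Sigma$ is isomorphic to the sum of $B_\infty$ and the $\C^{\overline v}$ for the new places $v$. Comparing with \eqref{phi} gives $\Psi=(-1)^{r-1}d\,\Phi_1$. Together with \eqref{psi1}, this proves the formula.
\end{proof}

\subsection{Deligne's conjecture}
\begin{proof}[Proof of Theorem \ref{main}]
If $n=1$, class field theory shows that $N_m(R)=c_m$ for all $m$ when the product of the local characters is trivial, and that $N_m(R)=0$ otherwise. Assume $n\geq2$.

Let $\infty\in S$ be a place above which $R$ is indecomposable. Its eigenvalues there define a character $\xi$ of $\kappa_\infty^\times$. Choose a place $v\notin S$ and a character $\xi'$ of $\kappa_v^\times$ such that $\xi\xi'$ is trivial on $\F_q^\times$. By class field theory, there is a rank one local system on $X-\{\infty,v\}$ with these inertia characters. Tensoring with its inverse commutes with Frobenius. It identifies the local systems with datum $R$ with those having a tame datum on $S\cup\{v\}$ that is principal unipotent at $\infty$. We may therefore assume that $R$ is principal unipotent at $\infty$.

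Apply Theorem \ref{formula} with $\Sigma=\{\infty\}$. The functions $\Phi$ and $\Theta$ lie in $\cL$. So do the signs, by Lemma \ref{coeff} applied to $T$ and to $\Sigma$. Thus $m\mapsto N_m(R)$ lies in $\cL$, and Lemma \ref{borel} completes the proof.
\end{proof}

Corollary \ref{corDF} is a special case.

\begin{proof}[Proof of Corollary \ref{corOne}]
Take $T=\varnothing$ and $d=1$, so that $B_\infty=0$ and every $\delta(f^k)$ is $1$. There are $c_1$ classes $\eta$. By Corollary \ref{spectral}, the left side is $\sum_k\chi(\bG_k)t^k$. By Theorem \ref{euler}, so is the right side.
\end{proof}

\begin{thebibliography}{BCGP}

\bibitem[AMP]{AMP} A. Ash, J. Miller, and P. Patzt, \emph{Hopf algebras, Steinberg modules, and the unstable cohomology of $\mathrm{SL}_n(\Z)$ and $\GL_n(\Z)$}, arXiv:2404.13776.

\bibitem[Bo]{Bo} \'E. Borel, \emph{Sur une application d'un th\'eor\`eme de M. Hadamard}, Bull. Sci. Math. \textbf{18} (1894).

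\bibitem[BCGP]{BCGP} F. Brown, M. Chan, S. Galatius, and S. Payne, \emph{Hopf algebras in the cohomology of $\mathcal A_g$, $\GL_n(\Z)$, and $\mathrm{SL}_n(\Z)$}, arXiv:2405.11528.

\bibitem[Br]{Br} K. S. Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra \textbf{24} (1982).

\bibitem[De]{De} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque \textbf{369} (2015).

\bibitem[DF]{DF} P. Deligne and Y. Z. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. \textbf{178} (2013).

\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981).

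\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960).

\bibitem[Fl]{Fl} Y. Z. Flicker, \emph{Counting rank two local systems with at most one, unipotent, monodromy}, Amer. J. Math. \textbf{137} (2015).

\bibitem[Gra]{Gra} D. R. Grayson, \emph{Finite generation of $K$-groups of a curve over a finite field (after Daniel Quillen)}, Lecture Notes in Math. 966, Springer, 1982.

\bibitem[Gro]{Gro} B. H. Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. \textbf{133} (2011).

\bibitem[Ha]{Ha} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. \textbf{42} (1977).

\bibitem[HN]{HN} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212} (1975).

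\bibitem[HLR]{HLR} T. Hausel, E. Letellier, and F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. \textbf{160} (2011).

\bibitem[KY]{KY} S. Kondo and S. Yasuda, \emph{The Borel--Moore homology of an arithmetic quotient of the Bruhat--Tits building of PGL of a non-archimedean local field in positive characteristic and modular symbols}, preprint.

\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Lau]{Lau} G. Laumon, \emph{Cohomology of Drinfeld modular varieties}, Parts I and II, Cambridge University Press, 1996 and 1997.

\bibitem[L\"u]{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Lu]{Lu} G. Lusztig, \emph{The discrete series of $\GL_n$ over a finite field}, Ann. of Math. Studies 81, 1974.

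\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem[MPP]{MPP} J. Miller, U. Pal, and P. Patzt, \emph{Comodule algebras and the cohomology of symplectic groups}, arXiv:2611.25190.

\bibitem[SZ]{SZ} P. Schneider and E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. \textbf{517} (1999).

\bibitem[SiZ]{SiZ} A. J. Silberger and E.-W. Zink, \emph{Explicit Shintani base change and the Macdonald correspondence for characters of $\GL_n(k)$}, J. Algebra \textbf{319} (2008).

\bibitem[Yu1]{Yu1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023).

\bibitem[Yu2]{Yu2} H. Yu, \emph{Rank 2 $\ell$-adic local systems and Higgs bundles over a curve}, preprint, 2023.

\bibitem[Yu3]{Yu3} H. Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, preprint, 2023.

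\bibitem[Ze]{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).

\end{thebibliography}

\end{document}
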